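\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Co}{\mathbb C}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}

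\title{The Tate conjecture for powers of abelian varieties of dimension at most five in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Tate conjecture for all powers of an abelian variety of dimension at most five over a finitely generated field of positive characteristic. This includes fourfolds of Mumford type, for whose powers the Hodge conjecture is open. We show that every such fourfold lifts to a Mumford fourfold up to isogeny. We then construct the missing cycles in characteristic $p$, by letting Markman's secant complexes vary in a pencil of isogenous abelian varieties.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $k$ be a finitely generated field of characteristic $p>0$, and let $\ell\ne p$ be a prime. Our main result is the following.

\begin{thm}\label{thmTate}
Let $A$ be an abelian variety of dimension at most five over $k$. For all $n\ge1$ and $r\ge0$, the cycle class map
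\[
\CH^r(A^n)_{\Q_\ell}\to H^{2r}(A^n_{\ol k},\Q_\ell(r))^{\Gal(k^{\mathrm{sep}}/k)}
\]
is surjective.
\end{thm}

Broe's theorem \cite{Bro} is the case where $k$ is finite, $\dim A=4$ and $n=1$.

Call an abelian fourfold \textbf{of Mumford type} if the derived group of its connected $\ell$-adic monodromy group acts on $H^1(A_{\ol k},\ol\Q_\ell)$ as $\mathrm{SL}_2^3$ does on the tensor product of its three standard representations. The square of such a fourfold carries Tate classes which come neither from divisors nor from Weil classes. Their analogues over $\Co$ are not known to be algebraic in general. Most of the paper concerns these classes, and the work is divided between two theorems.

\begin{thm}\label{thmLift}
Every fourfold of Mumford type over $k$ is geometrically isogenous to the reduction of a Mumford fourfold \cite{Mum} in characteristic zero.
\end{thm}

For the second theorem, let $K$ be an imaginary quadratic field in which $p$ is inert. Let $H$ be the hermitian space over $K$ of signature $(5,1)$ and determinant $-1$; it is split at every finite place. Let $\mc S$ be the smooth PEL moduli scheme over $\mc O_{K,(p)}$ attached to $H$, with hyperspecial level at $p$ and small level away from $p$ \cite{Kot}.

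\begin{thm}\label{thmConiveau}
Let $B$ be the abelian sixfold at a geometric point of $\mc S$ of characteristic $p$. There are an abelian variety $J$ and an algebraic correspondence which maps $H^1(J,\Q_\ell)(-1)$ isomorphically onto $\bigwedge^3_KH^1(B,\Q_\ell)\subseteq H^3(B,\Q_\ell)$.
\end{thm}

\begin{rem}
We do not prove the conjecture for all abelian varieties over $k$. Already in dimension six one meets Weil classes of non-split discriminant, and Weil classes for quartic CM fields, which our construction does not reach. The construction uses inseparable isogenies, and gives no cycles in characteristic zero.
\end{rem}

\subsection*{Prior work on the Tate and Hodge conjectures}
Tate, Zarhin and Mori proved the conjecture for divisors on abelian varieties in characteristic $p$; see \cite[XII.2.5]{MB85}. Markman \cite{Mar} proved that Weil classes on abelian sixfolds of split Weil type are algebraic, and Broe deduced his theorem from this. Still over finite fields, Li treated fivefolds and powers of fourfolds \cite{Li1,Li2}. OpenAI then proved the Hodge conjecture for CM abelian varieties \cite{OAI1}. By work of Milne, this settles the Tate conjecture for all abelian varieties over finite fields; see the survey \cite{Mil26}.

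Over finitely generated fields, the closest result is that of Broe and Jiang \cite{BJ}, who prove the conjecture for $A$ itself when $A$ is a fourfold. They classify monodromy groups up to dimension four using crystalline monodromy and Serre--Tate lifting, and Sections \ref{secMon} and \ref{secDet} use the same tools. For Mumford type they only need that the Tate classes on $A$ are generated by divisors. They leave open their Mumford--Tate conjecture for this type, which follows from Theorem \ref{thmLift}. Xia \cite{Xia1,Xia2} obtained such liftings for generically ordinary families under additional hypotheses. The idea of lifting a curve together with a $p$-divisible group of height two is taken from his work, and the construction of that group from a rank two local system follows Krishnamoorthy \cite{Kri}.

Algebraicity of the Kuga--Satake correspondence would supply the cycles on powers of Mumford fourfolds over $\Co$. A preprint asserting this \cite{OAI2} has been withdrawn, and we do not use it. The only cases of the Hodge conjecture we use are those of \cite{Mar} and \cite{OAI1}.

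\subsection*{Sketch of the proof of Theorem \ref{thmTate}}
Integrality of Newton polygons determines the derived monodromy group of $A$. Outside of Mumford type, the exceptional classes on powers of $A$ then come from relations among determinants. We lift these to Weil classes.

If $A$ is of Mumford type, Theorem \ref{thmLift} produces a sixfold $B$ on $\mc S$ such that $H^1(A)(-1)$ occurs in $\bigwedge^3_KH^1(B)$. Theorem \ref{thmConiveau} and the Tate conjecture for homomorphisms make this inclusion algebraic. The exceptional classes on powers of $A$ then come from endomorphisms of $B$.

For Theorem \ref{thmConiveau} we need a family of codimension-two cycles on $B$ with nonconstant Abel--Jacobi invariant. A Jacobian threefold $X_0$ of $p$-rank one lies in a pencil of isogenous Jacobians, and a height computation shows that the Ceresa cycle varies in this pencil. Hence so do the Chern classes of Markman's complexes on the squares of these Jacobians. The sixfold $X_0\otimes K$ is isogenous to a point of $\mc S$, and we show that the whole family of complexes follows this point as it moves in $\mc S$.

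\subsection*{Structure of the paper}
Section \ref{secNotation} restates the conjecture in terms of groups. Section \ref{secMon} determines the monodromy, and Section \ref{secDet} treats determinants. Theorems \ref{thmConiveau} and \ref{thmLift} are proved in Sections \ref{secCycles} and \ref{secLift}. Section \ref{secProof} proves Theorem \ref{thmTate}, and Section \ref{secCons} draws some consequences.

\section{Notation and conventions}\label{secNotation}
Put $\F=\ol\F_p$, and fix an isomorphism $\ol\Q_\ell\cong\ol\Q_p$. Unless a ground field is named, abelian varieties are taken over an algebraically closed field of characteristic $p$. We enlarge this field freely, which changes neither homomorphisms nor algebraic classes. An abelian variety is \textbf{constant} if it is isogenous to one defined over $\F$. We write $V(A)=H^1(A,\ol\Q_\ell)$. If an imaginary quadratic field acts on $A$, its eigenspaces are $V_\tau(A)$ and $V_{\ol\tau}(A)$. Tate twists are omitted in computations of cycle classes.

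\subsection{Monodromy groups}
Let $G_A$ be the identity component of the Zariski closure in $\mathrm{GL}(V(A))$ of the Galois group of a finitely generated field of definition. Let $\mu$ be its character on $\ol\Q_\ell(-1)$. By the theorem of Tate, Zarhin and Mori, $G_A$ is reductive and
\begin{equation}\label{eqZarhin}
\Hom_{G_{A\times B}}(V(A),V(B))=\Hom(B,A)\otimes\ol\Q_\ell .
\end{equation}

\subsection{Motivic Galois groups}
The main theorem of \cite{OAI1}, combined with \cite{Mil99,Mil02}, gives the following.

\begin{thm}\label{thmInput}
The Tate conjecture holds for abelian varieties over finite fields. On abelian varieties over any algebraically closed field, $\ell$-adic homological equivalence coincides with numerical equivalence.
\end{thm}

Thus homological motives of abelian varieties form a semisimple Tannakian category. Let $M_A\subseteq\mathrm{GL}(V(A))$ be the group attached to the motive of $A$. Its invariants in $H^{2r}(A^n,\ol\Q_\ell(r))$ are the linear combinations of algebraic classes, and $G_A\subseteq M_A$. Theorem \ref{thmTate} follows from the equality $G_A=M_A$, by averaging cycles over a finite extension of $k$.

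A character of $M_A$ is \textbf{constant} if, for some constant $A_0$, it agrees on $M_{A\times A_0}$ with a character of $M_{A_0}$. Constant characters form a group containing $\mu$.

\begin{lem}\label{lemConst}
A constant character which is trivial on $G_A$ is trivial.
\end{lem}
\begin{proof}
The group $G_{A\times A_0}$ surjects onto $G_{A_0}$, which equals $M_{A_0}$ by Theorem \ref{thmInput}.
\end{proof}

\section{Monodromy in dimension at most five}\label{secMon}

\subsection{Slopes}
Extend $A$ to an abelian scheme over a smooth connected variety $S$ over a finite field, with connected monodromy group $G=G_A$. Let $\mc V$ be the associated overconvergent $F$-isocrystal.

We use the theorem on companions, due to Lafforgue, Deligne, Drinfeld, Abe, Abe--Esnault and Kedlaya; see \cite{Dri,Ked}. It says that an irreducible lisse $\ol\Q_\ell$-sheaf on $S$ with finite determinant has its Frobenius traces in a number field. Moreover, each Galois conjugate of this system of traces comes from a unique irreducible lisse sheaf, and from a unique irreducible overconvergent $F$-isocrystal with coefficients in $\ol\Q_p$.

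Since $V(A)$ has rational traces, companions define an action of $\Gal(\ol\Q/\Q)$ on the isomorphism classes of representations of $G$. They also match these with the objects of the tensor category generated by $\mc V\otimes\ol\Q_p$. Both correspondences are induced by isomorphisms of monodromy groups (\cite{KLV}, \cite[Theorem 1.2.1]{DA20}). In particular $\Gal(\ol\Q/\Q)$ permutes the simple ideals of $\Lie G$.

By a theorem of Serre (see \cite{DA20}), there is a closed point $s\in S$ whose Frobenius generates a dense subgroup of a maximal torus of $G$. The \textbf{slopes} of a representation of $G$ are the $p$-adic valuations of its eigenvalues at $s$, normalized so that $\mu$ has slope one. The slopes of $V(A)$ lie in $[0,1]$.

\begin{lem}\label{lemSlopes}
The following hold.
\begin{enumerate}[(i)]
\item An irreducible representation of $G$ whose conjugates are all isoclinic has dimension one. A character whose conjugates all have slope zero is trivial.
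\item If a sum of simple ideals of $\Lie G$ is stable under $\Gal(\ol\Q_p/\Q_p)$, then the sum of its positive slopes is an integer. This also holds at every other closed point of $S$.
\item Let $\mf h_1,\dots,\mf h_n$ be a Galois orbit of ideals isomorphic to $\mf{sl}_2$. Let $U\subseteq V(A)$ be irreducible, of highest weight $k_i$ for $\mf h_i$. Then $\sum k_i\le n$. If equality holds, then every other simple ideal acts trivially on $U$, and each conjugate of $U$ has both $0$ and $1$ as slopes.
\end{enumerate}
\end{lem}
\begin{proof}
A Weil number which is a unit at every finite place is a root of unity. Hence a character of the maximal torus with such a value at Frobenius is trivial. This gives (i).

The Lie algebra of the $p$-adic monodromy group is a subobject of $\mc V\otimes\mc V^\vee$ defined over $\Q_p$. Its simple ideals are pairwise non-isomorphic representations, so the sum in (ii) corresponds to a Galois-stable subobject. This is an $F$-isocrystal with coefficients in $\Q_p$, and its Newton polygons have integral vertices.

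For (iii), let $-a_i,0,a_i$ be the slopes of $\mf h_i$, with $a_i\ge0$. By (i) and (ii), $\sum a_i\ge1$. The difference between the extreme slopes of $U$ is at most one. It equals $\sum k_ia_i$ plus nonnegative contributions from the other simple ideals. Average this over the conjugates of $U$. The first term becomes $(\sum k_i)(\sum a_i)/n$. By (i), any other ideal acting nontrivially on $U$ has positive average contribution. The claims follow.
\end{proof}

\subsection{The classification}
Let $A$ be simple of dimension $g$. Let $E$ be the center of $\End^0(A)$, with $[E:\Q]=e$ and $[\End^0(A):E]=t^2$. By \eqref{eqZarhin},
\[
V(A)\cong\bigoplus_{\sigma:E\to\ol\Q_\ell}V_\sigma^{\oplus t},
\]
where the $V_\sigma$ are irreducible, pairwise non-isomorphic, and form one Galois orbit. Their dimension $m$ satisfies $etm=2g$, and a polarization gives $V_{\ol\sigma}\cong V_\sigma^\vee\otimes\mu$. If $m=1$, then $A$ has complex multiplication, so it is constant by Grothendieck's theorem. Let $G_\sigma$ be the image of $G^{\mathrm{der}}$ in $\mathrm{GL}(V_\sigma)$.

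\begin{prop}\label{propClass}
If $A$ is simple and not constant, and $g\le5$, then one of the following holds.
\begin{enumerate}[(a)]
\item $E$ is totally real and $G_\sigma=\mathrm{Sp}_m$.
\item $E=\Q$, $t=2$, $m=g\in\{4,5\}$ and $G_\sigma=\mathrm{SO}_m$.
\item $E$ is imaginary quadratic, $t=1$, $m=g\ge3$ and $G_\sigma=\mathrm{SL}_m$.
\item $E$ is a quartic CM field, $t=1$, $g=4$, $m=2$ and $G^{\mathrm{der}}=\mathrm{SL}_2^2$.
\item $\End^0(A)=\Q$ and $A$ is of Mumford type.
\end{enumerate}
In each case the simple ideals of $\Lie G$ form one Galois orbit.
\end{prop}
\begin{proof}
Suppose $m=2$. Then $G_\sigma=\mathrm{SL}_2$, and the simple ideals form one orbit, say of size $n$. If $E$ is totally real, we are in case (a). Otherwise $n\le e/2\le2$. If $n=1$, Lemma \ref{lemSlopes} shows that every $V_\sigma$ has slopes $0,1$, and then that $\det V_\sigma=\mu$. This gives $V_{\ol\sigma}\cong V_\sigma$, which is false. So we are in case (d). From now on $m\ge3$, so $(e,t)$ is $(1,1)$, $(1,2)$ or $(2,1)$.

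Suppose $E=\Q$. Then $V_\sigma$ is self-dual. It is symplectic with $m\le10$ if $t=1$, and $m\le5$ if $t=2$. If there is an ideal $\mf{sl}_2$, all its conjugates act with the same highest weight. By Lemma \ref{lemSlopes}(iii), $V_\sigma$ is then the tensor product of their standard representations. This gives (b) with $m=4$, or (e). Otherwise each tensor factor of $V_\sigma$ is self-dual of dimension at least four, so there is only one. The self-dual representations of simple Lie algebras of rank at least two within the given bounds are the standard ones of $\mf{sp}_m$ and $\mf{so}_5$.

Suppose $E$ is real quadratic. Then $V_\sigma$ is symplectic of dimension four. If $G_\sigma\ne\mathrm{Sp}_4$, then $V_\sigma$ is the symmetric cube for an ideal $\mf{sl}_2$ with at most two conjugates. Lemma \ref{lemSlopes}(iii) excludes this.

Suppose finally that $E$ is imaginary quadratic and $G_\sigma\ne\mathrm{SL}_m$. Since $m\le5$, the representation of $G_\sigma$ is self-dual. Hence $V_\sigma^{\otimes2}$ contains a unique character $\chi$, and the slopes of $V_\sigma$ are symmetric about half the slope of $\chi$. The other conjugate of $\chi$ is $\mu^2\chi^{-1}$. If $p$ does not split in $E$, these two have the same slope, namely one. If $p$ splits, the $F$-isocrystals attached to $V_\sigma$ and $\chi$ have coefficients in $\Q_p$, so $\chi$ has slope $0$, $1$ or $2$. The values $0$ and $2$ would make $V_\sigma$ and $V_{\ol\sigma}$ isoclinic, contrary to Lemma \ref{lemSlopes}(i). In both cases $\chi=\mu$, and again $V_{\ol\sigma}\cong V_\sigma$, a contradiction.
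\end{proof}

For general $A$, let $\sigma$ run over the embeddings of the centers of all the distinct simple isogeny factors. Let $L_A$ be the group of similitudes of a polarization which commute with $\End(A)$ and act on each factor $A'$ of Mumford type through $G_{A'}$.

\begin{cor}\label{corDer}
Suppose that the distinct nonconstant simple factors of $A$ have total dimension at most five. Then the common kernel in $L_A$ of $\mu$ and all the $\det V_\sigma$ is $G_A^{\mathrm{der}}$.
\end{cor}
\begin{proof}
By Proposition \ref{propClass}, this kernel is the product of the $G_\sigma$ over the pairs $\{\sigma,\ol\sigma\}$. It equals $G_A^{\mathrm{der}}$ unless some simple ideal acts nontrivially on both $V_\sigma$ and $V_{\sigma'}$, with $\sigma'\ne\sigma,\ol\sigma$.

If both are in case (a), they differ by a character. This character has finite order, as one sees from determinants, so it is trivial. That contradicts \eqref{eqZarhin}. Otherwise they belong to different simple factors, one of which has dimension three or four and is not in case (a). In dimension three the ideal is $\mf{sl}_3$, which does not occur for a curve or a surface. In dimension four the other factor is an elliptic curve, so the ideal is a Galois-invariant $\mf{sl}_2$. No such ideal occurs in cases (b)--(e).
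\end{proof}

\section{Determinant characters}\label{secDet}
The last step of the following proof, adding CM elliptic curves to reach a sixfold of split Weil type, is the device used in \cite{Mil22,Bro}.

\begin{prop}\label{propDet}
Let an imaginary quadratic field $K$ act on an abelian variety $B$ of dimension $g$. Suppose that $g\le4$, or that $g=5$ and $p$ does not split in $K$. Then $\det V_\tau(B)$ is a constant character of $M_B$.
\end{prop}
\begin{proof}
We may take the ground field to be countable. Choose a polarization whose Rosati involution conjugates $K$. We first lift $B[p^\infty]$, up to isogeny and with these structures, to a finite extension of the Witt ring.

If $p$ splits, the group is isogenous to $\mc G\times\mc G^\vee$, and any lift of $\mc G$ will do. Otherwise it is isogenous to
\[
\mc G\times\mc G^\vee\times\Sigma_1\times\dots\times\Sigma_{g-2r}.
\]
Here $\mc G$ is the part of slopes less than $1/2$, of height $2r\le4$. The $\Sigma_i$ are $K_p$-stable, mutually orthogonal, and supersingular of height two. We may assume that $\mc O_{K_p}$ acts on $\mc G$. Then $\mc G$ is \'etale or a one-dimensional $\mc O_{K_p}$-module, so it lifts. The resulting lift of $\mc G\times\mc G^\vee$ has signature $(r,r)$, $(3,1)$ or $(1,3)$. Each $\Sigma_i$ lifts up to isogeny to a Lubin--Tate group of either signature. Its quasi-polarization lifts too, being unique up to a scalar. When $g=5$, we can therefore make the total signature $(3,2)$ or $(2,3)$.

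By the Serre--Tate and Grothendieck existence theorems, a variety isogenous to $B$ has a lift $\wt B$ with $K$-action, say of signature $(a,b)$. If $ab=0$, then $\wt B$ is isogenous to a power of a CM elliptic curve, and $B$ is constant. Otherwise $a,b\le3$. Multiply $\wt B$ by $6-g\ge1$ elliptic curves with complex multiplication by $K$, so as to obtain signature $(3,3)$. Scale the polarization on one of them to make the hermitian determinant $-1$ modulo norms. The Weil classes of this sixfold are algebraic by \cite[Theorem 1.5.1]{Mar}. After specialization, the product of $\det V_\tau(B)$ with a constant character equals $\mu^3$.
\end{proof}

\section{Cycles on unitary sixfolds}\label{secCycles}
In this section $K$ and $\mc S$ are as in Theorem \ref{thmConiveau}. An abelian scheme over a base $T$ which is isogenous to $X_0\times T$ has cohomology $H^*(T)\otimes H^*(X_0)$, and we use this identification throughout.

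\subsection{A pencil of Ceresa cycles}
\begin{lem}\label{lemPencil}
There are a smooth projective curve $T$ over $\F$, a principally polarized threefold $X_0$ over $\F$ of $p$-rank one, and a smooth plane quartic $C$ over $\F(T)$ with the following properties.
\begin{enumerate}[(i)]
\item The Jacobian $(X,\theta)$ of $C$ is isogenous to $X_0$, compatibly with polarizations up to a scalar.
\item There is a divisor class $\xi$ with $4\xi=K_C$. Embed $C$ in $X$ using $\xi$. Over an affine open subset of $T$, its class is $\theta^2/2+\gamma$, where $\gamma\in H^1(T)\otimes H^3(X_0)$ is nonzero and $\theta\gamma=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The locus of $p$-rank one in $\mc A_3$ has dimension four. It meets the hyperelliptic locus in dimension three \cite{GP,PZ}, and the locus of products in dimension two. So it contains the Jacobian $X_0$ of a smooth plane quartic. The local-local part of $X_0[p^\infty]$ is supersingular of dimension two, and hence lies in a Moret-Bailly pencil \cite{KO}. Applying the corresponding isogenies to $X_0$ gives a non-isotrivial family of principally polarized threefolds over $\mathbb P^1$.

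After a finite base change to $T$, this family is the Jacobian $\mc X$ of a semistable fibration $\mc C\to T$ of compact type with regular total space, and $\xi$ exists on the generic fiber $C$. Let $\lambda>0$ be the degree of the Hodge bundle, and let $\delta$ be the total number of nodes in the fibers. Then
\begin{equation}\label{eqSlopeIneq}
\delta\le3\lambda .
\end{equation}
Indeed, on $\ol{\mc M}_3$ over $\Z$, the determinant of $\mathrm{Sym}^2H^0(\omega)\to H^0(\omega^2)$ defines a section of the line bundle of class $9\lambda-\delta_0-3\delta_1$ \cite{HM}. This section does not vanish at smooth plane quartics.

The embedding of $C$ extends to a map $\mc C\to\mc X$. Write its class as $\theta^2/2+\gamma+\gamma_2$, with $\gamma\in H^1(T)\otimes H^3(X_0)$ and $\gamma_2\in H^2(T)\otimes H^2(X_0)$. Zhang's formula for the N\'eron--Tate height of a curve \cite{Zh93,Zh10} reads, in genus three,
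\[
\theta^2\cdot[\mc C]=\tfrac38\,\omega_a^2,\qquad \omega_a^2=\omega_{\mc C/T}^2-\tfrac53\delta .
\]
Since $\omega_{\mc C/T}^2=12\lambda-\delta$, inequality \eqref{eqSlopeIneq} gives
\begin{equation}\label{eqHeight}
\theta^2\cdot[\mc C]=\tfrac92\lambda-\delta\ge\tfrac32\lambda .
\end{equation}

On the other hand, the Pontryagin square of $[\mc C]$ over $T$ is $2\Theta$, where $\Theta$ is a symmetric relative theta divisor. By Grothendieck--Riemann--Roch, $\Theta$ has class $\theta+\frac\lambda2[\text{fiber}]$. Comparing K\"unneth components, we find
\[
(\theta^2/2)*\gamma=0,\qquad \theta^2\cdot[\mc C]+\gamma*\gamma=\lambda .
\]
Convolution with $\theta^2/2$ is the Lefschetz lowering operator, so $\gamma$ is primitive. By \eqref{eqHeight}, $\gamma*\gamma\ne0$.
\end{proof}

The class $\gamma$ stays nonzero on every smooth curve dominating $T$. We may therefore replace $T$ by an affine open subset of a finite cover when convenient. Let $\kappa$ be an algebraic closure of $\F(T)$.

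\subsection{Secant complexes}
The construction in this subsection, and the semiregularity argument in the next, are due to Markman \cite{Mar}. We give details because we need them in characteristic $p$ and over $T$.

We first choose $d$ divisible by $2p$, with $K=\Q(\sqrt{-d})$, and a cyclic subgroup $\Gamma_0\subseteq X(\kappa)$ of order $n=d+1$ which meets $C-C$ only in $0$. To do so, write $K=\Q(\sqrt{-d_0})$ and put $d=d_0\prod_{r\le N}r^2$, the product being over primes. Every prime factor of $n$ exceeds $N$, and $\log n=O(N)$. Hence $\sum_{1<e\mid n}1/e$ tends to zero as $N\to\infty$. The surface $C-C$ has class $2\theta$. Intersecting it with the preimages under $[e]$ of two general members of $|3\Theta|$ through $0$ shows that it contains at most $108e^4$ points of $X[e]$. So the proportion of $g\in X[n]$ with $jg\in C-C$ for some $0<j<n$ is at most $108\sum_{1<e\mid n}1/e$. This is less than one for large $N$.

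Let $Z$ be the disjoint union of the $\Gamma_0$-translates of $C$, and put $\mc I=\mc I_Z(\Theta)$. Since $K_C=4\xi$, the zero-cycle $\ch_3(\mc O_C)$ has no component in $H^1(T)\otimes H^5(X_0)$. With $\alpha=\sqrt{-d}$ and $c_\pm=\frac12(1\pm\alpha^{-1})$, Lemma \ref{lemPencil} gives
\begin{equation}\label{eqSecant}
\ch(\mc I)=e^\theta\bigl(1-n\theta^2/2-n\gamma+2n\theta^3/6\bigr)=c_+e^{\alpha\theta}+c_-e^{-\alpha\theta}-n\gamma .
\end{equation}

For a class $f$ on $X$ and a linear form $w$ in the coordinates of a power of $X$, write $f(w)$ for the pullback. This makes sense for $w$ with coefficients in $\ol\Q_\ell$. The Poincar\'e bundle $\mc P$ has class $\theta(x,y)=\theta(x+y)-\theta(x)-\theta(y)$.

Let $Y=X\times X$, with coordinates $(a,b)$. Let $\sqrt{-d}$ act by $(a,b)\mapsto(b,-da)$, and polarize $Y$ by $h=d\theta(a)+\theta(b)$. The signature is $(3,3)$, and the eigenspaces of $K$ on $H^1(Y)$ are the pullbacks of $H^1(X)$ by $b\pm\alpha a$. Define
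\[
\mc F=R\mathrm{pr}_{(a,b)*}\bigl(\mc I(x)\otimes^{L}\mc I(x+a)\otimes\mc P(x,b)\bigr),\qquad \mc E=[2]^*\mc F\otimes\mc P^2 .
\]
Thus $\mc F$ is the image of $\mc I\boxtimes\mc I$ under a derived equivalence. Substituting $x=y-a/2$ gives $\ch(\mc E)=[2]^*v$, where
\[
v=\int_y\ch(\mc I)(y-a/2)\,\ch(\mc I)(y+a/2)\,e^{\theta(y,b)} .
\]

\begin{lem}\label{lemChern}
The component of $v$ in $H^0(T)\otimes H^*(Y)$ is a linear combination of powers of $h$ and Weil classes. The components of $v$ in $H^1(T)\otimes\bigwedge^3V_\tau(Y)$ and $H^1(T)\otimes\bigwedge^3V_{\ol\tau}(Y)$ are both nonzero.
\end{lem}
\begin{proof}
Expand using \eqref{eqSecant}. For $\beta=\pm\alpha$ we have
\begin{align*}
\int_y e^{\beta\theta(y-a/2)+\beta\theta(y+a/2)+\theta(y,b)}&=(2\beta)^3e^{-h/(2\beta)},\\
\int_y e^{\beta\theta(y-a/2)-\beta\theta(y+a/2)+\theta(y,b)}&=\int_ye^{\theta(y,b-\beta a)} .
\end{align*}
The second class is, up to sign, the pullback of the class of a point by $b-\beta a$. This proves the first claim.

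Let $\hat\gamma(b)=\int_z\gamma(z)e^{\theta(z,b)}$, a nonzero element of $H^1(T)\otimes H^3(X_0)$. Substituting $z=y+a/2$ and using $\theta\gamma=0$, we get
\[
\int_y\gamma(y+a/2)\,e^{\beta\theta(y-a/2)+\theta(y,b)}=\hat\gamma(b-\beta a)\,e^{\beta\theta(a)-\theta(a,b)/2}.
\]
The remaining cross terms follow by replacing $a$ with $-a$. Since $c_++c_-=1$, the component of $v$ in $H^1(T)\otimes H^3(Y)$ is $-n\hat\gamma(b+\alpha a)-n\hat\gamma(b-\alpha a)$.
\end{proof}

\subsection{Deforming the complex}
We now regard $Y$ and $\mc E$ as objects over $\kappa$. Semiregularity will be used only in characteristic zero. A bound on tangent spaces then carries the result to characteristic $p$.

\begin{prop}\label{propDeform}
Let $\mc O$ be a valuation ring with algebraically closed fraction field, which contains $\kappa$ and has residue field $\kappa$. Let $Y_{\mc O}$ be a deformation of $(Y,\sqrt{-d},h)$ whose $p$-divisible group, with these structures, is constant. Then $\mc E$ extends to a perfect complex on $Y_{\mc O}$.
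\end{prop}
\begin{proof}
\emph{Step 1: a base of mixed characteristic.} Lift $C$, its embedding, $\mc O(\Theta)$ and $\Gamma_0$ to $W(\kappa)$. This lifts $Y$ to some $\wt Y$, and lifts $\mc I$, $\mc F$ and $\mc E$. The ring $\Lambda=W(\mc O)$ is a henselian local domain. It contains $W(\kappa)$, and maps onto both $W(\kappa)$ and $\mc O$. By Serre--Tate, the constant group $\wt Y[p^\infty]_\Lambda$ defines a lift $Y_\Lambda$ of $Y_{\mc O}$, with its endomorphism and polarization. Its pullback to $W(\kappa)$ is $\wt Y$, and its torsion subgroup schemes are constant.

The scheme $Y_\Lambda$, its structures, and the trivializations of its $2n$-torsion and that of its dual are defined over a finitely generated $W(\kappa)$-subalgebra of $\Lambda$. Let $\Lambda_0\subseteq\Lambda$ be the image of the henselization of this algebra at the prime below the maximal ideal of $\Lambda$. Then $\Lambda_0$ is an excellent henselian local domain with residue field $\kappa$.

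\emph{Step 2: a moduli space.} Let $\mc H$ be the theta group of $\mc P^2$, an extension of $\wt Y[2]$ by $\mathbb G_m$. The functor $[2]^*(-)\otimes\mc P^2$ identifies complexes on $\wt Y$ with $\mc H$-equivariant complexes of weight one. Since the $2$-torsion is constant, $\mc H$ also acts on $Y_{\Lambda_0}$. Equivariant complexes of weight one are twisted complexes for an Azumaya algebra on $Y_{\Lambda_0}/Y_{\Lambda_0}[2]$. The simple perfect ones without negative self-extensions have a moduli space $\mf M$, an algebraic space locally of finite type over $\Lambda_0$. This follows from \cite{Lie}, applied to the associated Severi--Brauer scheme.

The $n$-torsion points of $Y\times Y^\vee$ act on $\mf M$ by translation and tensor product. The equivalences leading from $\mc I_Z\boxtimes\mc I_Z$ to $\mc E$ carry translations by $\Gamma_0^2$ to a group $\Gamma$ of such points. Thus $\mc E$ defines a closed point $z$ of the fixed locus $\mf M^\Gamma$. Its lift defines a point $\wt z$ of characteristic zero specializing to $z$.

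At either point, the tangent space of the fiber of $\mf M^\Gamma$ over $\Lambda_0$ is $\Ext^1(\mc F,\mc F)^\Gamma$. As $n$ is invertible, obstructions lie in $\Ext^2(\mc F,\mc F)^\Gamma$. Moreover
\[
\Ext^*(\mc F,\mc F)^\Gamma=\mc R\otimes\mc R,\qquad \mc R=\Ext^*_{X/\Gamma_0}(\mc I_C,\mc I_C).
\]
The local-to-global sequence gives $\dim\mc R^1\le3+h^0(N_C)$, where $N_C$ is the normal bundle. For a plane quartic, $H^0(\omega)^{\otimes2}\to H^0(\omega^2)$ is surjective, so $h^0(N_C)=3$. Hence $\dim\mc R^1\le6$ in both characteristics. In particular the fiber of $\mf M^\Gamma$ has dimension at most $12$ at $z$.

\emph{Step 3: smoothness at $\wt z$.} Work in characteristic zero. Infinitesimal translations and twists of $\mc I$ give a map $H^0(T_X)\oplus H^1(\mc O_X)\to\mc R^1$. By \eqref{eqSecant}, the trace of the product of three elements $(u_i,\eta_i)$ is, up to signs,
\[
c_+\bigwedge_{i=1}^3(\eta_i+\alpha\,u_i\lrcorner\,\theta)+c_-\bigwedge_{i=1}^3(\eta_i-\alpha\,u_i\lrcorner\,\theta)\in H^3(\mc O_X).
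\]
No nonzero vector contracts this trilinear form to zero. Hence the map is an isomorphism, and by Serre duality $\mc R$ is generated by $\mc R^1$.

It follows that $\Ext^4(\mc F,\mc F)^\Gamma$ is spanned by products of classes coming from $H^0(T_Y)\oplus H^1(\mc O_Y)$. Dually, the semiregularity map
\[
\Ext^2(\mc F,\mc F)^\Gamma\to\bigoplus_qH^{q+2}(Y,\Omega^q)
\]
is injective. It remains injective on these classes after passing to the complex underlying $\mc E$, since that composes it with $[2]^*$ and multiplication by $\ch(\mc P^2)$.

By Lemma \ref{lemChern}, whose first assertion holds equally in characteristic zero, $\ch(\mc E)$ stays in the Hodge filtration under every deformation of $(Y,\sqrt{-d},h)$. Pridham's theorem \cite{Pri} says that in this situation the semiregularity map kills the obstruction to lifting a perfect complex across a small extension of Artin rings. So all obstructions vanish, and $\mf M^\Gamma$ is smooth over $\Lambda_0$ at $\wt z$, of relative dimension $12$.

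\emph{Step 4: return to characteristic $p$.} Work in an \'etale chart at $z$, and let $\mf Z$ be an irreducible component through $\wt z$. It contains $z$, and it dominates $\Spec\Lambda_0$ with generic fiber of dimension $12$. By the dimension formula, $\dim\mc O_{\mf Z,z}=\dim\Lambda_0+12$. By Step 2, some quotient $\Lambda_1$ of $\mc O_{\mf Z,z}$ by $12$ elements of the maximal ideal is quasi-finite over $\Lambda_0$. It is then finite, because $\Lambda_0$ is henselian. Since $\dim\Lambda_1\ge\dim\Lambda_0$, the map $\Spec\Lambda_1\to\Spec\Lambda_0$ is surjective. Therefore $\Lambda_0\to\mc O$ extends to $\Lambda_1$. This gives an $\mc O$-point of $\mf M$ through $z$, and it comes from a complex because $\mc O$ is strictly henselian.
\end{proof}

\subsection{Proof of Theorem \ref{thmConiveau}}
\emph{Step 1: reduction to one generic point.} The conclusion of the theorem is stable under specialization in $\mc S$. Indeed, $J$ has potentially good reduction by the N\'eron--Ogg--Shafarevich criterion, and the correspondence specializes.

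The scheme $\mc S$ has a smooth compactification whose boundary has relative normal crossings \cite{Lan}. Hence its geometric special and generic fibers have the same components and the same $\ell$-adic geometric monodromy. Prime-to-$p$ Hecke operators permute the components transitively (\cite[\S\S7--8]{Kot}, \cite[Lemma 2.2.5]{Kis}). So it suffices to treat the geometric generic point of one component of $\mc S_\F$.

At that point $G_B\supseteq\mathrm{SL}_6$, so $\bigwedge^3V_\tau(B)$ and $\bigwedge^3V_{\ol\tau}(B)$ are irreducible. It is enough to find a correspondence from a curve whose action on $H^1$ projects nontrivially to both. Using the action of $K$, we then get a surjection onto $\bigwedge^3_KH^1(B)$ from $H^1(J')(-1)$, with $J'$ a power of a Jacobian. Semisimplicity gives $J$ as a factor of $J'$.

\emph{Step 2: a point of $\mc S$.} Let $\Sigma$ be the Lubin--Tate group for $K_p$ over $\F$, of signature $(1,0)$. The supersingular part of $X_0[p^\infty]$ is isogenous, with its polarization, to the square of a group of height two. So the supersingular part of $(X_0\otimes\mc O_K)[p^\infty]$ is isogenous to $(N\oplus N)\otimes_{K_p}\Sigma$ for a hermitian plane $N$. The space $N\oplus N$ has square determinant, so it contains a self-dual lattice. The ordinary part has signature $(1,1)$.

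Thus $X_0\otimes\mc O_K$ is isogenous to a sixfold $B_x$ with $\mc O_K$-action of signature $(5,1)$ and a polarization of degree prime to $p$. Its hermitian spaces away from $p$ are split. It therefore defines a point $x\in\mc S(\F)$. (A similar change of signature appears in \cite{BJ}.)

Let $R=\F[[u]]$. Choose a map $\Spec R\to\mc S_\F$ which sends the closed point to $x$ and the generic point to a generic point, and let $B_R$ be the resulting abelian scheme. Signature $(5,1)$ allows $p$-rank at most two, so the $p$-rank of $B_R$ is constant. The local-local subquotient of $B_R[p^\infty]$ has signature $(4,0)$, so it has no nontrivial deformations. The \'etale and multiplicative parts are constant, and they split off over the perfection of $R$. Over that ring, $B_R[p^\infty]$ is thus constant together with its endomorphisms and polarization.

\emph{Step 3: the family of cycles.} Let $\Omega$ be an algebraic closure of $\F((u))$, with valuation ring $\ol R$. Extend the Gauss valuation of $\Omega(T)$ to an algebraic closure, and let $\mc O$ be its valuation ring. It contains $\ol R$ and $\kappa$, and has residue field $\kappa$. The kernel of a $K$-linear isogeny $B_{x,\kappa}\to Y$ as above extends to a constant subgroup of $B_{\mc O}$. The quotient $Y_{\mc O}$ satisfies the hypotheses of Proposition \ref{propDeform}. Extend $\mc E$ to $Y_{\mc O}$, and pull it back to $B_{\mc O}$.

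This complex is defined over $\mc O\cap L$ for a finite extension $L$ of $\Omega(T)$. By the reduced fiber theorem, $\mc O\cap L$ is the local ring of a smooth affine curve $U$ over $\ol R$ at the generic point of its special fiber $U_\F$. After enlarging $L$ and shrinking $U$, we obtain a perfect complex on $B_U$ whose restriction over $U_\F$ is the pullback of $\mc E$. Consider its class
\[
\ch_2\in H^4(B_U)=\bigoplus_iH^i(U)\otimes H^{4-i}(B_x).
\]
By Lemma \ref{lemChern}, its components in $H^1(U)\otimes\bigwedge^3V_\tau$ and $H^1(U)\otimes\bigwedge^3V_{\ol\tau}$ are nonzero, since they are nonzero on $U_\F$.

The scheme $U$ is normal and integral, so $H^1(U)$ injects into $H^1(U_\Omega)$. Both components are therefore nonzero on $U_\Omega$. Extending the cycle $\ch_2$ over the smooth completion of $U_\Omega$ gives the correspondence required in Step 1. \qed

\section{Lifting fourfolds of Mumford type}\label{secLift}

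\subsection{Norms of $p$-divisible groups}
Let $F_v/\Q_p$ be a finite extension, with ring of integers $\mc O_v$ and uniformizer $\varpi$. In this section $\kappa$ is any algebraically closed extension of its residue field, and $\breve{\mc O}$ is the complete unramified extension of $\mc O_v$ with residue field $\kappa$. By a \textbf{module of height two} we mean a $p$-divisible group of dimension one and height $2[F_v:\Q_p]$ with a strict action of $\mc O_v$. For an $F$-isocrystal $\mc W$ with coefficients in $F_v$, let $\Nm\mc W$ be its tensor induction to $\Q_p$. Over $\ol\Q_p$ this is the tensor product of the conjugates of $\mc W$.

\begin{lem}\label{lemNorm}
Let $\mc G$ be a module of height two on a smooth curve over $\kappa$, or on a smooth formal curve over $\breve{\mc O}$. There are a $p$-divisible group $\Nm\mc G$, a rank one $\Z_p$-local system $\mathbb L$, and an isogeny $\Nm\mc G\to(\Nm\mc G)^\vee\otimes\mathbb L$, all compatible with base change. Over $\kappa$, the $F$-isocrystal of $\Nm\mc G$ is the tensor induction of that of $\mc G$, and the isogeny is induced by the determinant pairing.
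\end{lem}
\begin{proof}
On these bases, $p$-divisible groups are equivalent to locally free prismatic crystals with a Frobenius map $\varphi$ whose cokernel is killed by the ideal $I$ of the prism \cite{ALB}. The admissibility condition of that paper is automatic, because the bases locally have quasisyntomic covers by perfectoid rings.

Choose a lattice in the tensor induction of $F_v^2$ which is stable under the monoid scheme $\mathrm{Res}_{\mc O_v/\Z_p}\mathrm M_2$. For each $\Z_p$-algebra $P$, it defines a functor $\Nm$ from locally free $P\otimes\mc O_v$-modules of rank two to locally free $P$-modules. This functor commutes with base change and sends a scalar to its norm.

Let $\mf D$ be the crystal of $\mc G$. We check that $\Nm\mf D$ is a crystal of the required kind. This is a local question, so we may assume that the base is a formal curve, and evaluate on a relative Breuil--Kisin prism $(P,I)$. The rings $P$ and $P\otimes\mc O_v$ are regular, so $\mf D$ is locally free of rank two over the latter. The kernel of $P\otimes\mc O_v\to P/I$ is generated by an element $\zeta=(\varpi-u,1,\dots,1)$, whose norm generates $I$. By strictness, the cokernel of $\varphi$ is an invertible module over $(P\otimes\mc O_v)/\zeta$. Hence $\varphi\psi=\zeta$ for some $\psi$, and $\Nm(\varphi)\Nm(\psi)$ generates $I$, as required.

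Likewise the norm of $\det\mf D$ is the crystal of a twist of $\mu_{p^\infty}$. A fixed multiple of the determinant pairing is integral on the chosen lattice, and gives the isogeny.
\end{proof}

\subsection{Proof of Theorem \ref{thmLift}}
\emph{Step 1: a proper curve.} Replace $A$ within its geometric isogeny class so that the transcendence degree of $k$ is minimal. It is positive, since $A$ is not constant. After a finite extension, $A$ has a full level structure, and so it is semistable. Write $k$ as the function field of a regular projective curve over a subfield $k_0$, and put $\kappa=\ol k_0$. By minimality, $A$ is not isogenous to a variety defined over $\kappa$. Spread the curve out to a smooth variety $S$ over a finite field.

At a closed point of the curve, the logarithm of inertia has square zero on $V(A)$. So it lies in just one of the three ideals $\mf h_1,\mf h_2,\mf h_3$. The other two are unramified there, and hence so are their companions. The three ideals are conjugate by Proposition \ref{propClass}, so the logarithm is zero. Thus $A$ has good reduction on the whole curve, and we may assume that it extends over $S$.

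\emph{Step 2: a rank two $F$-isocrystal.} After a finite \'etale cover of $S$, we have
\[
V(A)\cong W_1\otimes W_2\otimes W_3\otimes\mu^{1/2},
\]
with $W_i$ lisse of rank two and trivial determinant. The $W_i$ have finitely many conjugates, each a quadratic twist of some $W_j$. After a further cover, $\Gal(\ol\Q/\Q)$ permutes the $W_i$. They are then indexed by the embeddings of a cubic field $F$ containing the traces of $W_1$.

For a place $w\mid p$ of $F$, put $n_w=[F_w:\Q_p]$. At a closed point of $S$, let $\pm a_w/2$ be the slopes of the $W_i$ belonging to $w$, with $a_w\ge0$. Then $\sum n_wa_w\le1$, and each $n_wa_w$ is an integer by Lemma \ref{lemSlopes}(ii). The condition $a_w\ne0$ is open, and some $a_w$ is nonzero at $s$. So there is a place $v$ with $a_v=1/n_v$ at $s$, while $a_w=0$ everywhere for $w\ne v$.

Take the crystalline companion of a $W_i$ belonging to $v$. After enlarging the finite field, twist it by a constant power of $\varpi$ of slope $1/(2n_v)$. The result $\mc W$ has traces in $F_v$, slopes in $[0,1]$ everywhere, and slopes $0,1/n_v$ at $s$. It is irreducible and isomorphic to its conjugates over $F_v$. The Brauer obstruction to descending it to $F_v$ can be computed on the unit-root line of its fiber at $s$, and this line descends. So $\mc W$ has coefficients in $F_v$, as in \cite[Lemma 9.5]{Kri}.

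Over $\ol\Q_p$ we now have $\mc V\cong\Nm\mc W\otimes\mc U$, with $\mc U$ unit-root. The other irreducible summands of $(\Nm\mc W)^\vee\otimes\mc V$ are not isoclinic, so $\mc U$ is its largest overconvergent unit-root subobject. Hence $\mc U$ and the decomposition are defined over $\Q_p$. The same description applies to $\mc V^\vee(-1)$. It shows that a polarization of $\mc V$ is the tensor product of the determinant pairing on $\Nm\mc W$ with a pairing of unit-root objects.

\emph{Step 3: a module of height two.} Let $C$ be a smooth projective curve over $\kappa$ obtained from our curve by base change and normalization. On $C$, an $F$-isocrystal with slopes in $[0,1]$ comes from a $p$-divisible group, uniquely up to isogeny \cite{dJ,DA25}. So $\mc W$ comes from a group $\mc G$ of dimension one, on which we may assume that $\mc O_v$ acts. The action on $\Lie\mc G$ is through a map $\mc O_v\to\kappa$, so $\mc G$ is a module of height two. The unit-root object $\mc U$ corresponds to a $\Z_p$-local system $\mathbb U$. There is then an abelian scheme $\mc A$ over $C$, isogenous to the given one, with
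\[
\mc A[p^\infty]\cong\Nm\mc G\otimes\mathbb U .
\]
It is not isotrivial, so its Hodge bundle has positive degree \cite{MB85}. Choose $\mc G$ within its isogeny class so that this degree is minimal.

We claim that the Kodaira--Spencer map of $\mc G$ is nonzero. Otherwise the preimage $\mf D'$ of the Hodge filtration in the Dieudonn\'e crystal $\mf D$ is horizontal. It is then a Dieudonn\'e crystal, and Verschiebung identifies $\mf D$ with its Frobenius pullback. By \cite{dJ}, $\mc G$ is the Frobenius pullback of an isogenous module $\mc G'$. Replacing $\mc G$ by $\mc G'$ divides the degree by $p$, a contradiction.

\emph{Step 4: lifting.} Suppose that $(C,\mc G)$ has been lifted to $\breve{\mc O}/\varpi^i$, and choose a lift of the curve to the next order. By Grothendieck--Messing theory for strict modules \cite{Fal}, local lifts of $\mc G$ form a torsor under a line bundle $\mc N$ on $C$. The obstruction to a global lift lies in $H^1(C,\mc N)$. Changing the lift of the curve changes it by an element of the image of the Kodaira--Spencer map $H^1(C,T_C)\to H^1(C,\mc N)$. This map is surjective, since $T_C\to\mc N$ is a nonzero map of line bundles. By induction, $(C,\mc G)$ lifts to a pair $(\wt C,\wt{\mc G})$ over $\breve{\mc O}$.

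The local system $\mathbb U$ lifts uniquely. The group $\Nm\wt{\mc G}\otimes\mathbb U$ lifts $\mc A[p^\infty]$, and a multiple of the polarization lifts by Step 2 and Lemma \ref{lemNorm}. By the Serre--Tate and Grothendieck existence theorems, we obtain an abelian scheme over a smooth projective curve $\wt C$ over $\breve{\mc O}$. Its generic fiber $\wt A$ reduces, at the generic point of $C$, to a variety isogenous to $A$.

Identify an algebraic closure of the function field of $\wt C$ with $\Co$. We have $\End(\wt A_\Co)=\Z$ by specialization. By \cite{MZ}, either the Mumford--Tate group $\MT(\wt A)$ is $\mathrm{GSp}_8$, or $\wt A$ is a Mumford fourfold. The connected geometric monodromy group of the family is normal in $\MT(\wt A)^{\mathrm{der}}$. It is nontrivial, because the Hodge bundle has positive degree. It has dimension at most nine, because the $\ell$-adic representation factors through $\pi_1(\wt C)=\pi_1(C)$. This excludes $\mathrm{GSp}_8$. \qed

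\medskip
Recall from \cite{Mum,MZ} that $\MT(\wt A)^{\mathrm{der}}$ is the image of the norm one group $D^1$ of a quaternion algebra $D$ over a totally real cubic field. From now on $F$ denotes this field. The algebra $D$ splits at exactly one real place, and its corestriction to $\Q$ is split.

\begin{lem}\label{lemSplit}
For the lift just constructed, there is an imaginary quadratic field $K$, inert at $p$, such that $FK$ splits $D$.
\end{lem}
\begin{proof}
Above each rational prime, $F$ has at most one place of even degree. At a prime $r\ne p$ below the discriminant of $D$, we require $K_r$ to be a quadratic field which does not embed in the completion at such a place. At $p$, the unramified quadratic extension works unless $D$ ramifies at a place of degree two. In that case $D$ ramifies at both places above $p$, since its corestriction is split.

Suppose this happens. A finite \'etale cover of $\wt C$, given by an $\ell$-adic level structure, dominates over $\Co$ a Shimura curve for $D$ of positive genus and maximal level at $p$. By \v Cerednik's theorem \cite{Che}, the Jacobian of the Shimura curve has potentially toric reduction. But it is an isogeny factor of the Jacobian of a curve with good reduction, which is impossible.
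\end{proof}

\section{Proof of Theorem \ref{thmTate}}\label{secProof}

\begin{prop}\label{propMumford}
If $A$ is of Mumford type, then $M_A=G_A$.
\end{prop}
\begin{proof}
Take $\wt A$, $D$ and $K=\Q(\sqrt{-d})$ as in Lemma \ref{lemSplit}. Put $E=FK$, and write $D=(-d,\delta)_F$. The reduced norm makes $D$ a hermitian plane $\langle1,-\delta\rangle$ over $E$, with special unitary group $D^1$. Its trace to $K$ has signature $(5,1)$ and determinant $-N_{F/\Q}(\delta)$ modulo squares. The corestriction of $D$ is $(-d,N_{F/\Q}(\delta))$ and is split, so $N_{F/\Q}(\delta)$ is a norm from $K$. The trace form is therefore the space $H$.

The Hodge structure of $\wt A$ determines a negative line in $H_{\mathbb R}$, and hence a polarized sixfold $\wt B$ with $E$-action. For the appropriate embedding of $K$ in $\Co$, the two Hodge structures define the same map to the adjoint group of $D^1$. Thus $\MT(\wt A\times\wt B)$ lies in the product of the diagonal image of $D^1$ with a central torus. We choose $\wt B$ in its isogeny class so that it is a point of $\mc S$.

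By Deligne's theorem \cite{Del}, an open subgroup of the Galois group acts through $\MT(\wt A\times\wt B)$. The kernel of the projection to $\MT(\wt A)$ contains no nontrivial unipotent element. Since $\wt A$ has good reduction, $\wt B$ has potentially good reduction. Let $B$ be its reduction. Then $B$ is a point of $\mc S$, and $G_{A\times B}\subseteq\MT(\wt A\times\wt B)_{\ol\Q_\ell}$.

Let $V_\tau(B)=N_1\oplus N_2\oplus N_3$ be the decomposition under $E$, and put
\[
N=N_1\otimes N_2\otimes N_3\subseteq{\textstyle\bigwedge^3}V_\tau(B).
\]
As representations of $G_{A\times B}$, we have $N\cong V(A)\otimes\chi$ for a character $\chi$. The values of $\det V_\tau(B)$ at Frobenius elements are Weil numbers of weight six in $K$. As $p$ is inert, $\det V_\tau(B)=\mu^3$. Then $\det N=\mu^{12}$, so $\chi^8=\mu^8$ and $\chi=\mu$.

By Theorem \ref{thmConiveau}, there is an embedding $N(1)\to V(J)$ which is equivariant for $M=M_{A\times B\times J}$. The composite $V(A)\cong N(1)\to V(J)$ is $M$-equivariant by \eqref{eqZarhin}. Hence $V(A)\cong N(1)$ as representations of $M$. Since $M$ commutes with $E$, it acts on $N(1)$ through the image of $\prod\mathrm{GL}(N_i)$. This image is connected of dimension ten, and $\dim G_A=10$. So $M_A=G_A$.
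\end{proof}

Now let $A$ be any abelian variety of dimension at most five. By Proposition \ref{propMumford}, we have $G_A\subseteq M_A\subseteq L_A$. By Corollary \ref{corDer}, the quotient $L_A/G_A^{\mathrm{der}}$ is diagonalizable, with character group generated by $\mu$ and the $\det V_\sigma$. Let $\chi$ be a monomial in these characters which is trivial on $G_A$. We must show that $\chi$ is trivial on $M_A$. By Lemma \ref{lemConst}, it is enough to show that $\chi$ is constant.

The character $\det V_\sigma$ is constant for a constant factor. It is a power of $\mu$ in cases (a) and (e) of Proposition \ref{propClass}. In case (b), choose an imaginary quadratic subfield of the quaternion algebra in which $p$ does not split. Then $V_\sigma\cong V_\tau$, and $\det V_\sigma$ is constant by Proposition \ref{propDet}. That proposition also covers case (c), unless $g=5$ and $p$ splits in $E$. In that situation $A$ is simple and $\chi=(\det V_\sigma)^a\mu^b$. Comparing weights gives $5a+2b=0$. But $\det V_\sigma$ has integral slope, which cannot be $5/2$, so $a=b=0$.

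It remains to treat $A\sim A'\times A''$, where $A'$ is in case (d) and $\dim A''\le1$. Let $\sigma_1,\ol\sigma_1,\sigma_2,\ol\sigma_2$ be the embeddings of the quartic field $E$, and put $\delta_i=\mu^{-1}\det V_{\sigma_i}$. These are nontrivial on $G_A$, because $V_{\sigma_i}\not\cong V_{\ol\sigma_i}$. If $A''$ is a constant ordinary elliptic curve, let $\epsilon$ be the ratio of its two characters. Otherwise put $\epsilon=1$. Since $\chi$ has weight zero,
\[
\chi=\delta_1^a\delta_2^b\epsilon^c ,
\]
and we may assume $(a,b)\ne(0,0)$.

If $E$ is not biquadratic, the odd part of the Galois module $\Q[\Hom(E,\ol\Q)]$ is irreducible. Then $\delta_1,\delta_2$ span an irreducible plane in $X^*(G_A)_\Q$. It meets the Galois-stable subspace spanned by $\epsilon$ trivially, which contradicts the triviality of $\chi$. So $E$ contains two imaginary quadratic fields. By Proposition \ref{propDet}, the characters $\delta_1\delta_2$ and $\delta_1\delta_2^{-1}$ are constant. Thus $\chi$ is constant if $a+b$ is even.

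Suppose $a+b$ is odd. In the relation
\[
(\delta_1\delta_2)^{a+b}(\delta_1\delta_2^{-1})^{a-b}\epsilon^{2c}=1\quad\text{on }G_A,
\]
the first two exponents are nonzero. The Galois group acts on $\delta_1\delta_2$ and $\delta_1\delta_2^{-1}$ through different quadratic characters, so one of the two is trivial on $G_A$. After relabeling, $\delta_1=\delta_2$ on $G_A$, and the Frobenius values of $\delta_1$ lie in the field $K$ on which $\sigma_1$ and $\sigma_2$ agree.

By Lemma \ref{lemSlopes}(i), $\delta_1$ has nonzero slope, so $p$ splits in $K$. Hence $\det V_\tau(A')=\mu^2\delta_1^2$ has integral slope. If $\delta_1$ had slope $\pm1$, every $V_\sigma$ belonging to $A'$ would be isoclinic, contrary to the same lemma. So $\delta_1$ has slope $\pm1/2$. Since $\epsilon$ has integral slope and $a+b$ is odd, $\chi$ has nonzero slope, a contradiction. Therefore $M_A=G_A$, and Theorem \ref{thmTate} follows. \qed

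\section{Consequences of Theorem \ref{thmTate}}\label{secCons}

\begin{cor}
The Tate conjecture holds for all powers of a smooth projective geometrically connected curve of genus at most five over $k$.
\end{cor}
\begin{proof}
After a finite extension of $k$, the motive of such a power is a summand of a sum of Tate twists of motives of powers of the Jacobian.
\end{proof}

\begin{cor}
Let $\wt A$ be an abelian scheme of relative dimension at most five over a discrete valuation ring of mixed characteristic, for example a Mumford fourfold with good reduction. Every Hodge class on a power of its geometric generic fiber specializes to a $\Q_\ell$-linear combination of algebraic classes.
\end{cor}
\begin{proof}
By \cite{Del}, the specialization is a Tate class over a finitely generated field of definition.
\end{proof}

In most cases the proof also allows an additional constant factor of any dimension.

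\begin{cor}
Let $A$ be as in Theorem \ref{thmTate}. Suppose that no simple factor of $A_{\ol k}$ is in case (d) of Proposition \ref{propClass}, or in case (c) with $g=5$ and $p$ split in $E$. Then the Tate conjecture holds for all powers of $A\times A_0$, for every constant abelian variety $A_0$ over $k$.
\end{cor}
\begin{proof}
Corollary \ref{corDer} applies to $A\times A_0$, and all the characters $\det V_\sigma$ are constant. Lemma \ref{lemConst} then gives $M_{A\times A_0}=G_{A\times A_0}$.
\end{proof}

\end{document}
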